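\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,mathrsfs}
\numberwithin{equation}{section}

\title{Birationally rigid forms of rational prime Fano threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\pr}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sM}{\mathcal{M}}
\newcommand{\sJ}{\mathcal{J}}
\newcommand{\sU}{\mathcal{U}}
\newcommand{\sE}{\mathcal{E}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\dm}{\mathfrak{m}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Bir}{\operatorname{Bir}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\length}{\operatorname{length}}
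\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\LGr}{\operatorname{LGr}}
\newcommand{\step}[1]{\smallskip\noindent\underline{\textbf{Step #1}}\\}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}

\begin{document}

\begin{abstract}
Prime Fano threefolds of genus $7$ and $9$ are rational over an algebraically closed
field. We show that over other fields they can be birationally rigid. Suppose that such
a threefold has no rational point. In genus $7$, if the degree of every curve is
divisible by $12$, then it is birationally superrigid. In genus $9$, if the degree of
every curve is divisible by $8$, then it is birationally rigid, and we determine its
birational automorphism group. Both cases occur over $\mathbb{Q}$. The other six
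families of rational Fano threefolds of Picard rank one have no birationally solid form.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\part{Preliminaries}

\section{Introduction}\label{section:intro}

Let $\Bbbk$ be a field of characteristic zero. Varieties, maps and linear systems are
defined over $\Bbbk$ unless we call them \emph{geometric}, and $\bar{X}$ denotes the base
change of $X$ to $\bar{\Bbbk}$. A \emph{prime Fano threefold} is a smooth Fano threefold
$X$ such that $H:=-K_X$ generates $\Pic\bar{X}$. Its \emph{genus} $g$ is given by
$H^3=2g-2$. A \emph{curve} is a reduced closed subscheme of pure dimension one, and its
\emph{degree} is taken with respect to $H$. A Fano threefold $X$ of Picard rank one is
\emph{birationally solid} if every Mori fiber space birational to $X$ has a point as its
base. It is \emph{birationally rigid} if every such Mori fiber space is isomorphic to $X$,
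and \emph{birationally superrigid} if in addition $\Bir(X)=\Aut(X)$.

Over $\bar{\Bbbk}$, the prime Fano threefolds $X_{2g-2}$ with $g\in\{7,9,10,12\}$ are
rational, and they carry many elementary links. Iskovskikh constructed links centered at
lines, and Takeuchi constructed links centered at conics and points (see \cite{IP, Tak}).
Recently, Fujita \cite{Fuj} constructed links centered at two totally disjoint lines for
$g\geq 9$. Over $\Bbbk$, a link is available only if its center is defined over $\Bbbk$.
For example, if a prime Fano threefold of genus $9$ contains a Galois-stable totally
disjoint pair of lines, then Fujita's link turns it into a conic bundle. Kuznetsov and
Prokhorov \cite{KP} used links of this kind to decide exactly when the forms of the eight
families
\begin{equation}\label{equation:eight}
\pr^3,\quad Q^3,\quad V_4,\quad V_5,\quad X_{12},\quad X_{16},\quad X_{18},\quad X_{22}
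\end{equation}
are rational over $\Bbbk$. Here $Q^3$ is the quadric and $V_d$ is a del Pezzo threefold of
degree $d$.

These works construct particular links. They leave open the problem of finding \emph{all}
links, and all Mori fiber spaces birational to a given form. In dimension two, the model
result is the theorem of Segre and Manin \cite{Man} that a smooth cubic surface of Picard
rank one is birationally rigid, although it is geometrically rational. The purpose of this
article is to prove a theorem of this type in dimension three.

\begin{thm}\label{thm:main}
Let $X$ be a prime Fano threefold of genus $g$ with $X(\Bbbk)=\emptyset$.
\begin{enumerate}
\item\label{thm:main1}
If $g=7$ and the degree of every curve in $X$ is divisible by $12$, then $X$ is
birationally superrigid.
\item\label{thm:main2}
If $g=9$ and the degree of every curve in $X$ is divisible by $8$, then $X$ is
birationally rigid. Moreover,
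\[
\Bir(X)\cong\Bigl(\mathop{\ast}_{\Gamma\in\sG}\Z/2\Z\Bigr)\rtimes\Aut(X),
\]
where the free product is taken over an infinite set $\sG$ of curves of degree $8$ and
arithmetic genus $2$ (see Definition \ref{definition:G}).
\end{enumerate}
\end{thm}

A form of $X_{12}$ with a rational point is rational \cite[Theorem 1.1]{KP}. So a form of
$X_{12}$ whose curves all have degree divisible by $12$ is either rational or birationally
superrigid.

The assumptions of Theorem \ref{thm:main} hold for generic linear sections of suitable
homogeneous varieties. Over $\Q$, they can be enforced at the real place and at one prime.

\begin{thm}\label{thm:examples}
For both $g=7$ and $g=9$, threefolds satisfying the assumptions of Theorem \ref{thm:main}
exist
\begin{enumerate}
\item\label{thm:examples1}
over a finitely generated purely transcendental extension of any given field of
characteristic zero, and
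\item\label{thm:examples2}
over $\Q$, where they are Zariski dense in the family.
\end{enumerate}
\end{thm}

The genera $7$ and $9$ are the only ones in which this phenomenon occurs.

\begin{thm}\label{thm:classification}
For a family in \eqref{equation:eight}, the following are equivalent:
\begin{enumerate}
\item
it has a birationally rigid form over some field of characteristic zero;
\item
it has a birationally solid form over some field of characteristic zero;
\item
it is $X_{12}$ or $X_{16}$.
\end{enumerate}
\end{thm}

We know of no earlier example of a smooth geometrically rational Fano threefold of
geometric Picard rank one which is birationally rigid, or even solid. Rigidity over
non-closed fields has been proved for nodal sextic double solids \cite{CP}, where the class
group may grow over $\bar{\Bbbk}$, and for conic bundles \cite{BP}. In our setting the class
group does not change under field extension. The degrees $12$ and $16$ are also far above
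the degree $4$ of the theorem of Iskovskikh and Manin \cite{IM}. We do not determine the
Mori fiber spaces birational to a form of $X_{16}$ which has a rational point.

Our proof doubles a non-canonical mobile boundary and applies Nadel vanishing. This device
is due to Cheltsov and Shramov \cite{CS} in equivariant geometry, and Stibitz and Zhuang
\cite{Zh} used it to bound colengths of multiplier ideals. The remaining centers may be
singular or reducible, and we cannot assume that they are general. We exclude them by a
Brill--Noether bound, by linkage, and by Riemann--Roch on possibly non-normal anti-canonical
surfaces.

The article has three parts. In \S\ref{section:mobile} and \S\ref{section:curves} we prepare
results on mobile linear systems and on curves of small degree. We prove Theorem
\ref{thm:main} in \S\ref{section:seven} and \S\ref{section:nine}. Theorems
\ref{thm:examples} and \ref{thm:classification} are proved in \S\ref{section:examples} and
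\S\ref{section:others}.

\section{On mobile linear systems}\label{section:mobile}

Let $X\subset\pr^{g+1}$ be an anti-canonically embedded prime Fano threefold of genus
$g\geq 7$. Every hyperplane section of $\bar{X}$ is integral. The intersection $B$ of two of
them is a one-dimensional Gorenstein scheme of degree $2g-2$ with $\omega_B\cong\sO_B(H)$.
The Koszul complex gives $h^0(\sO_B)=1$, $h^0(I_B(H))=2$ and $h^0(\sO_B(H))=g$.

Let $\sM\subset|nH|$ be a mobile linear system. Take general members $M_1,M_2\in\sM$ defined
over $\Bbbk$, and set
\[
D:=\tfrac{1}{n}\sM,\qquad Z:=\tfrac{1}{n^2}M_1\cdot M_2.
\]
Then $Z$ is an effective $1$-cycle of degree $2g-2$. For a divisorial valuation $v$ over
$\bar{X}$, let $a(v)$ be its discrepancy. If $v(D)>a(v)$, then the center of $v$ is called a
\emph{maximal center}. A geometric irreducible curve $\Delta$ is a maximal center if and
only if $\mult_\Delta D>1$.

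\begin{thm}\label{thm:standard}
\begin{enumerate}
\item\label{thm:standard1}
\textup{(Noether--Fano inequality, \cite[Theorem 4.2]{Co95}; see \cite[\S 3]{BP} for
non-closed fields.)} Every Mori fiber space $X'$ has a very ample linear system with the
following property. If $X\dashrightarrow X'$ is birational and is not an isomorphism, then
the strict transform of this system on $X$ has a maximal center.
\item\label{thm:standard2}
\textup{(\cite[Corollary 3.4]{Co00})} If a geometric point $x$ is a maximal center, then
$\mult_xZ>4$.
\item\label{thm:standard3}
\textup{(\cite[Theorem 3.1]{Co00})} Let $x\in C\subset T$ be a germ of a smooth curve on a
smooth surface, let $\mathcal{L}$ be a mobile linear system on $T$, and take rational
numbers $b\geq 0$ and $\mu>0$. If $(T,(1-b)C+\frac{1}{\mu}\mathcal{L})$ is not log canonical
at $x$, then two general members of $\mathcal{L}$ have local intersection number greater
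than $4b\mu^2$ at $x$.
\end{enumerate}
\end{thm}

Let $\sJ:=\sJ(X,(2-\varepsilon)D)$ be the multiplier ideal for $0<\varepsilon\ll 1$, and let
$\Xi\subset X$ be the subscheme it defines. Nadel vanishing \cite[\S 9.4]{L2} gives
$H^i(X,\sJ(H))=0$ for $i>0$. Hence
\begin{equation}\label{equation:nadel}
H^0(X,H)\to H^0(\sO_\Xi(H))\text{ is surjective},\qquad H^1(\sO_\Xi(H))=0.
\end{equation}
A curve which is a maximal center is contained in $\Xi$.

\begin{lemma}\label{lemma:multiplier}
\begin{enumerate}
\item\label{lemma:multiplier1}
Let $\Delta\subset\bar{\Xi}$ be a geometric irreducible curve. Then the coefficient of
$\Delta$ in $Z$ is greater than $1$. It is greater than $2$ if $\bar{\Xi}$ is not generically
reduced along $\Delta$.
\item\label{lemma:multiplier2}
If a geometric point $x$ is a maximal center, then $\sJ_x\subset\dm_x^2$. If equality holds,
then $\mult_xD>2$.
\end{enumerate}
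\end{lemma}

\begin{proof}
\eqref{lemma:multiplier1}
Let $T$ be a general hyperplane section and let $x\in T\cap\Delta$. Then $\sJ\sO_T$ is the
multiplier ideal of $(2-\varepsilon)D|_T$ (see \cite[\S 9.5]{L2}). If
$f\in\sO_{T,x}\setminus\sJ\sO_{T,x}$, then $(T,-\operatorname{div}f+2D|_T)$ is not log
canonical at $x$. We can always take $f=1$. In the non-reduced case we can take for $f$ a
local coordinate. Now apply Theorem \ref{thm:standard} \eqref{thm:standard3} with $\mu=n/2$
and with $b=1$ or $b=2$, respectively.

\eqref{lemma:multiplier2}
Let $v$ have center $x$, with $v(D)>a:=a(v)$. Every $f\in\sJ_x$ satisfies
\[
v(f)\geq\lfloor(2-\varepsilon)v(D)\rfloor-a\geq a.
\]
For any local coordinates $x_1,x_2,x_3$ at $x$ we have $a+1\geq\sum_iv(x_i)$, and so
$v(x_1)\leq a-1$. Hence $\sJ_x\subset\dm_x^2$. If equality holds, then
$2v(\dm_x)\geq a\geq 3v(\dm_x)-1$. This forces $a=2$, so $v$ is the valuation of the blowup
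of $x$.
\end{proof}

\begin{lemma}\label{lemma:minus-two}
Let $S$ be an integral Gorenstein projective surface over $\bar{\Bbbk}$ with
$\omega_S\cong\sO_S$, and let $\tilde{S}$ be the minimal resolution of its normalization.
For any irreducible curve $\Delta\not\subset\Sing S$, the strict transform
$\tilde{\Delta}\subset\tilde{S}$ satisfies $\tilde{\Delta}^2\geq-2$.
\end{lemma}

\begin{proof}
By the conductor formula and the negativity lemma, $-K_{\tilde{S}}$ is linearly equivalent to
an effective divisor supported over $\Sing S$. Thus $K_{\tilde{S}}\cdot\tilde{\Delta}\leq 0$,
and the assertion follows from adjunction.
\end{proof}

\section{Prime Fano threefolds and curves of small degree}\label{section:curves}

The next bound is a form of Lazarsfeld's Brill--Noether argument \cite{L1}.

\begin{proposition}\label{proposition:BN}
Let $X$ be a prime Fano threefold of genus $g\geq 7$. If a geometric curve
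$\Delta\subset\bar{X}$ of degree $d$ lies in a linear subspace $\pr^r$ with $r\leq d$ and
$r<g$, then $(d-r+1)(g-r)\leq g$.
\end{proposition}

\begin{proof}
We may assume that $\Bbbk$ is algebraically closed and uncountable. By the Noether--Lefschetz
theorem, a very general hyperplane section $T$ is a K3 surface with $\Pic T=\Z H$. The scheme
$\xi:=\Delta\cap T$ has length $d$ and lies in a $\pr^{r-1}$. Thus
$i:=h^1(T,I_\xi(H))\geq d-r$. Consider the universal extension
\[
0\to\sO_T^{\oplus i}\to\sF\to I_\xi(H)\to 0.
\]
The sheaf $\sF$ is torsion free, and $\Hom(\sF,\sO_T)=0$.

Suppose that $\sF$ is not slope stable. Since $c_1(\sF)$ generates $\Pic T$, the sheaf $\sF$
has a stable quotient of slope at most $0$. This quotient receives no nonzero map from
$I_\xi(H)$, so it has a nonzero section. By stability it is $\sO_T$, a contradiction.

Hence $\sF$ is simple, and its Mukai vector $(i+1,H,g-d+i)$ has square at least $-2$. This
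means $(i+1)(g-d+i)\leq g$, which implies the assertion.
\end{proof}

\begin{corollary}\label{corollary:BN}
Let $g\in\{7,9\}$. The following hold in $\bar{X}$.
\begin{enumerate}
\item\label{corollary:BN1}
Every irreducible curve of degree at most $4$ is smooth and rational. At most three lines
pass through a point, and at most one smooth conic passes through two distinct points.
\item\label{corollary:BN2}
If $g=7$, then a curve of degree $5$ spans at least a $\pr^4$. If $g=9$, then a curve of
degree $8$ spans at least a $\pr^6$.
\end{enumerate}
\end{corollary}

\begin{proof}
Proposition \ref{proposition:BN} gives \eqref{corollary:BN2}, and shows that a curve of degree
$d\leq 4$ spans at least a $\pr^d$. Four lines through a point lie in the embedded tangent
space $\pr^3$. Two conics through two common points also lie in a $\pr^3$. This gives
\eqref{corollary:BN1}.
\end{proof}

Let $\Delta$ be a geometric irreducible curve of degree $d$ spanning a $\pr^r$ with $r\geq2$,
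and let $p\neq q$ be geometric points. Cutting $\Delta$ by a hyperplane of $\pr^r$ through
$\{p,q\}\cap\Delta$ and general points of $\Delta$, we get
\begin{equation}\label{equation:mult}
\mult_p\Delta+\mult_q\Delta\leq d-r+2.
\end{equation}

We also recall the Mukai models over $\Bbbk$ (cf.\ \cite[\S 5]{Ku2}).

\begin{lemma}\label{lemma:mukai}
Let $g=9$ (resp., $g=10$). Then $X$ is a linear section of codimension $3$ (resp., $2$) of a
form $\M$ of $\LGr(3,6)$ (resp., of the adjoint fivefold of $\mathrm{G}_2$ in $\Gr(2,7)$). The
tautological subbundle $\sU\subset V\otimes\sO_\M$ is defined over $\Bbbk$.
\end{lemma}

\begin{proof}
Over $\bar{\Bbbk}$, this description exists and is canonical by \cite[Theorem 1.1]{BKM}. Thus
$\M$ descends to $\Bbbk$. The obstruction to the descent of $\sU$ and $V$ is a Brauer class.
It is killed by the rank of $\sU$, because $\det\sU|_{\bar{X}}\cong\omega_{\bar{X}}$. If $g=9$,
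it is also killed by $2$, because the symplectic form is canonical up to a scalar. If $g=10$,
it is also killed by $\dim V=7$. Hence it vanishes.
\end{proof}

\part{Birational rigidity}

\section{The case $g=7$}\label{section:seven}

\begin{proof}[Proof of Theorem \ref{thm:main} \eqref{thm:main1}]
By Theorem \ref{thm:standard} \eqref{thm:standard1}, it suffices to show that no mobile system
$\sM\subset|nH|$ has a maximal center. Suppose that $\sM$ has one. We derive a contradiction
in three steps.

\step{1}
By Lemma \ref{lemma:multiplier} \eqref{lemma:multiplier1}, the union of the curves in $\Xi$ has
degree less than $12$, so it is empty. Thus $\Xi$ is finite, and its length is at most $9$ by
\eqref{equation:nadel}. In particular, the maximal center is a point. Its Galois orbit has at
least two elements, and each contributes at least $4$ to the length by Lemma
\ref{lemma:multiplier} \eqref{lemma:multiplier2}. Hence the orbit consists of two points $p,q$,
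and each contributes exactly $4$. By the same lemma, $\mult_pD=\mult_qD>2$.

\step{2}
Since $h^0(X,H)=9$, there is a hyperplane section $T$, defined over $\Bbbk$, with
$b:=\mult_pT=\mult_qT\geq 2$. A general hyperplane section of $\bar{T}$ is an integral curve of
arithmetic genus $7$, so it has at most $7$ singular points. The one-dimensional part of
$\Sing T$ therefore has degree at most $7$, so it is empty.

The effective cycle $\frac{1}{n}M_1\cdot T$ has degree $12$, and its multiplicities at $p$ and
$q$ add up to more than $4b$. So there is a geometric irreducible curve $\Delta\subset\bar{T}$ of
some degree $d$ with
\[
\mu:=\mult_p\Delta+\mult_q\Delta>\frac{bd}{3}.
\]
The line through $p$ and $q$ is defined over $\Bbbk$, so it is not contained in $X$. Hence
$\mu\leq d$, and $b=2$.

\step{3}
Let $Y\to\bar{X}$ be the blowup of $p$ and $q$, with exceptional divisor $E$. The strict
transform $S$ of $\bar{T}$ belongs to $|H-2E|=|-K_Y|$. On the surface $\tilde{S}$ of Lemma
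\ref{lemma:minus-two} we have $H^2=12$, $H\cdot E=0$ and $E^2=-4$. That lemma and the Hodge
index theorem give
\[
-2\leq\tilde{\Delta}^2\leq\frac{d^2}{12}-\frac{\mu^2}{4}.
\]
Since $3\mu\geq 2d+1$, we get $d^2+4d\leq 71$, so $d\leq 6$. If $d=6$, then $\mu\geq 5$, which
violates the displayed inequality. If $d=5$, then $\mu\geq 4$, which contradicts
\eqref{equation:mult} and Corollary \ref{corollary:BN} \eqref{corollary:BN2}. Thus $d\leq 4$ and
$\Delta$ is smooth. It follows that $\mu\leq 2$ and $d\leq 2$.

So $\Delta$ is a line through $p$ or $q$, or a smooth conic through both. The union of all such
lines and conics is defined over $\Bbbk$. Its degree is at most $3+3+2<12$ by Corollary
\ref{corollary:BN} \eqref{corollary:BN1}. This is a contradiction.
\end{proof}

\section{The case $g=9$}\label{section:nine}

In \S\ref{section:nine}, $X$ is a prime Fano threefold of genus $9$ in which the degree of every
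curve is divisible by $8$. Except in Lemma \ref{lemma:pair}, we also assume that
$X(\Bbbk)=\emptyset$. A curve of degree $8$ is then irreducible over $\Bbbk$. So it has $1$, $2$,
$4$ or $8$ geometric components, and the Galois group permutes them transitively. We fix a
mobile system $\sM\subset|nH|$ and follow the notation of \S\ref{section:mobile}.

\subsection{Curves of degree eight}

\begin{lemma}\label{lemma:tree}
A geometrically connected curve $R\subset X$ of degree $8$ and arithmetic genus $0$ is smooth
and geometrically irreducible.
\end{lemma}

\begin{proof}
The components of $\bar{R}$ are smooth, and the incidence graph of its components and its
singular points is a tree. The Galois group preserves the two types of vertices, so it fixes a
vertex. Since $X(\Bbbk)=\emptyset$, this vertex is a component. By transitivity it is the only
component.
\end{proof}

Assume that $\dim\Xi=1$. By Lemma \ref{lemma:multiplier} \eqref{lemma:multiplier1}, the union
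$\Gamma$ of the curves in $\Xi$ has degree $8$, and $\Xi$ is generically reduced along $\Gamma$.
Set
\[
c:=\chi(\sO_\Gamma),\qquad l:=\dim_\Bbbk H^0(I_\Gamma/\sJ).
\]

\begin{lemma}\label{lemma:octic}
Assume that $\dim\Xi=1$.
\begin{enumerate}
\item\label{lemma:octic1}
The map $H^0(X,H)\to H^0(\sO_\Gamma(H))$ is surjective and $H^1(\sO_\Gamma(H))=0$. Moreover,
$h^0(I_\Gamma(H))=3-c$ and $l\leq 3-c$.
\item\label{lemma:octic2}
We have $c\in\{-1,0,1,2\}$. If $c=1$, then $\Gamma$ is smooth.
\item\label{lemma:octic3}
Every point of $\bar{\Gamma}$ has embedding dimension at most $2$. If $c=-1$, then
$\bar{\Gamma}$ has at most three singular points.
\end{enumerate}
\end{lemma}

\begin{proof}
\eqref{lemma:octic1}
The kernel of $\sO_\Xi\to\sO_\Gamma$ has finite support. So the assertion follows from
\eqref{equation:nadel}, $h^0(X,H)=11$ and $\chi(\sO_\Gamma(H))=8+c$.

\eqref{lemma:octic2}
Corollary \ref{corollary:BN} \eqref{corollary:BN2} gives $0\leq 3-c\leq 4$. The connected
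components of $\bar{\Gamma}$ all have the same Euler characteristic, which is at most $1$, and
their number is a power of $2$. Thus $c\neq 3$. If $c=1$, then $\bar{\Gamma}$ is connected and
Lemma \ref{lemma:tree} applies.

\eqref{lemma:octic3}
Let $r$ be the number of components of $\bar{\Gamma}$, and let $\delta$ be the sum of the
delta invariants of its singular points. If $r=1$, then $\delta\leq 1-c\leq 2$. No singular
point is fixed by the Galois group. So $\bar{\Gamma}$ is smooth, or has exactly two singular
points, which are nodes or cusps.

Assume that $r\geq 2$. The components are smooth and rational by Corollary \ref{corollary:BN},
so $\delta=r-c\leq r+1$. Suppose that $m\geq 3$ components pass through one point; then
$r\geq 4$. Let $s\geq 2$ be the size of the orbit of this point, and let $t$ be the number of
points of the orbit on each component. Then $sm=rt$ and $\delta\geq s(m-1)\geq 2rt/3$. If
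$t\geq 2$, then $\delta\geq 4r/3>r+1$, which is impossible. If $t=1$, then $r=8$ and $m=4$. This
gives four concurrent lines, contrary to Corollary \ref{corollary:BN}.

Hence every singular point has exactly two branches, both smooth, and so has embedding
dimension $2$. Let $t'$ be the length of the intersection of one component with the union of
the others. Then $2\delta=rt'$, so $c$ is even if $r\in\{4,8\}$. Therefore $c=-1$ implies $r=2$
and $\delta=3$.
\end{proof}

\subsection{Exclusion of points}

\begin{lemma}\label{lemma:pair}
Here we allow $X(\Bbbk)\neq\emptyset$. Let $\{p,q\}$ be a Galois-stable pair of distinct
geometric points. Then every effective $1$-cycle $R$ on $X$ satisfies
\[
\deg R\geq 2(\mult_pR+\mult_qR).
\]
\end{lemma}

\begin{proof}
We may assume that $R$ is a curve which is irreducible over $\Bbbk$. The sections of $H$ which
are singular at $p$ and $q$ form a vector space of dimension at least $3$. If one of them does
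not vanish on $R$, then intersecting it with $R$ gives the inequality.

Assume that they all vanish on $R$. Then $R$ lies in the intersection $B$ of two hyperplane
sections. If $\deg R=16$, then $R=B$, which contradicts $h^0(I_B(H))=2$. So $\deg R=8$. The
number $\mu:=\mult_p\Delta+\mult_q\Delta$ is the same for all components $\Delta$ of $\bar{R}$,
and we must show that $2\mu\leq\deg\Delta$. We use Corollary \ref{corollary:BN} in each case.
If $\deg\Delta=8$, then $\mu\leq 4$ by \eqref{equation:mult}. If $\deg\Delta=4$, then $\Delta$ is
smooth and $\mu\leq 2$. If $\deg\Delta=2$, then $\mu\leq 1$, since four conics cannot all pass
through $p$ and $q$. If $\deg\Delta=1$, then $\mu=0$, since at most six lines meet $\{p,q\}$.
\end{proof}

\begin{proposition}\label{proposition:points}
No geometric point is a maximal center.
\end{proposition}

\begin{proof}
Let $\Sigma$ be the Galois orbit of such a point. Then $\#\Sigma\geq 2$. If $\#\Sigma=2$, then
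Lemma \ref{lemma:pair} and Theorem \ref{thm:standard} \eqref{thm:standard2} give
$16=\deg Z>16$, which is absurd. If $\#\Sigma=3$, we pass to the cubic extension over which one
point of $\Sigma$ is rational. By taking norms, we see that the degrees of curves remain
divisible by $8$. The other two points form a Galois-stable pair, and we get the same
contradiction.

Assume that $\#\Sigma\geq 4$. We have $\sJ_x\subset\dm_x^2$ for all $x\in\Sigma$. If $\Xi$ were
finite, its length would be at least $16$, contrary to \eqref{equation:nadel}. So $\dim\Xi=1$, and
Lemma \ref{lemma:octic} gives
\[
4\geq 3-c\geq l\geq\sum_{x\in\Sigma}\dim\bigl((I_{\Gamma,x}+\dm_x^2)/\dm_x^2\bigr).
\]
The summand is $4$ if $x\notin\bar{\Gamma}$, is $2$ at a smooth point of $\bar{\Gamma}$, and is
$1$ at a singular point. Hence $c=-1$ and $\bar{\Gamma}$ has four singular points. This
contradicts Lemma \ref{lemma:octic} \eqref{lemma:octic3}.
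\end{proof}

\subsection{Curves as maximal centers}

Let $\Gamma\subset X$ be a curve of degree $8$ whose points all have embedding dimension at most
$2$, and set $c:=\chi(\sO_\Gamma)$. Let $\sigma\colon Y\to X$ be the blowup along $\Gamma$, with
exceptional divisor $E$. The singularities of $Y$ are isolated and of the form $zt=f(x,y)$, so $Y$
is Gorenstein and terminal. Set $L:=-K_Y=H-E$. We have $H^2\cdot E=0$, $H\cdot E^2=-8$ and
$E^3=2c-8$. Therefore
\begin{equation}\label{equation:numbers}
H^3=H^2\cdot L=16,\qquad H\cdot L^2=8,\qquad L^3=-2c.
\end{equation}
We call a curve in $\bar{Y}$ \emph{vertical} if $\sigma$ contracts it. The divisor $L$ is positive
on vertical curves.

\begin{definition}\label{definition:G}
Let $\sG$ be the set of curves $\Gamma$ as above such that $c=-1$, the system $|L|$ is base point
free, and the associated morphism contracts no divisor.
\end{definition}

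\begin{proposition}\label{proposition:curves}
If $\Gamma\subset X$ is an irreducible curve with $m:=\mult_\Gamma D>1$, then $\Gamma\in\sG$.
\end{proposition}

\begin{proof}
Since $\Gamma\subset\Xi$, Lemma \ref{lemma:octic} applies to $\Gamma$, and we may use the above
notation. The strict transform $D_Y$ of $D$ is mobile, and its class is
\begin{equation}\label{equation:DY}
H-mE=mL-(m-1)H.
\end{equation}
In particular, $L$ is big. We have $h^0(Y,L)=3-c$. If a hyperplane section has multiplicity $b$
along $\Gamma$, then
\[
0\leq H\cdot(H-bE)\cdot D_Y=16-8bm,
\]
so $b\leq 1$. Thus every $S\in|L|$ is the strict transform of a hyperplane section, and is
geometrically integral. For such an $S$, let $Z_S$ be $\frac{1}{n}$ times the restriction to $S$ of
the strict transform of a general member of $\sM$. It is effective, and \eqref{equation:numbers}
gives
\begin{equation}\label{equation:test}
H\cdot Z_S=16-8m<8,\qquad \Bigl(L+\frac{c}{4}H\Bigr)\cdot Z_S=(8+4c)(1-m)<0.
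\end{equation}
The rest of the proof has four steps.

\step{1}
Assume that $c\leq 0$, so that $h^0(I_\Gamma(H))\geq 3$. The base scheme of $|I_\Gamma(H)|$ lies in
the intersection $B$ of two members. Since $h^0(I_B(H))=2$, it is not equal to $B$. As $B$ has no
embedded points, the one-dimensional part of the base scheme has degree less than $16$, hence
degree $8$. So the base scheme agrees with $\Gamma$ outside a finite set, and the base locus of $|L|$
lies over that finite set. Thus $L$ is nef. Since $L$ is big, we get $L^3>0$ and $c=-1$.

On a Fano threefold with canonical Gorenstein singularities, the anti-canonical base locus is
empty, a point or an irreducible curve \cite[Theorem 0.5]{Shin}. Applying this to the
anti-canonical model of $\bar{Y}$, we see that the base locus of $|L|$ is empty or geometrically
connected. In the second case its image would be a rational point of $X$. So $|L|$ is base point
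free.

By \eqref{equation:DY}, every $L$-trivial curve is $D_Y$-negative. Since $D_Y$ is mobile, there are
only finitely many such curves. Hence $\Gamma\in\sG$.

\step{2}
Assume that $c=1$. Then $\Gamma$ is smooth and lies in a pencil of hyperplane sections, spanned by
$T_1$ and $T_2$. Set $B:=T_1\cap T_2$, and let $R\subset B$ be the subscheme linked to $\Gamma$. It is
Cohen--Macaulay of degree $8$. It is reduced, since $R_{\mathrm{red}}$ also has degree at least $8$.
Linkage gives an exact sequence
\[
0\to\omega_R\to\sO_B(H)\to\sO_\Gamma(H)\to 0.
\]
By Lemma \ref{lemma:octic} \eqref{lemma:octic1}, the map $H^0(\sO_B(H))\to H^0(\sO_\Gamma(H))$ is a
surjection of $9$-dimensional spaces, and $H^1(\sO_\Gamma(H))=0$. Thus $h^0(\omega_R)=0$ and
$h^1(\omega_R)=1$. By Lemma \ref{lemma:tree}, $R$ is smooth and geometrically irreducible. (We allow
$R=\Gamma$.)

The cycle $T_1\cdot T_2=\Gamma+R$ has multiplicity at most $2$ at every point. So $T_1$ and $T_2$ have
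no common singular point. The strict transform $S_i$ of $T_i$ contains the fiber over
$x\in\bar{\Gamma}$ only if $T_i$ is singular at $x$. Therefore $S_1\cdot S_2$ has no vertical
component. Since it pushes forward to $R$, it is a geometrically irreducible curve $R'$, with
$H\cdot R'=8$ and $L\cdot R'=-2$. Every $L$-negative curve lies in $S_1\cap S_2$. Hence
$L+\frac{1}{4}H$ is nef, which contradicts \eqref{equation:test}.

\step{3}
From now on, assume that $c=2$. Let $S$ be the unique member of $|L|$; it may be non-normal. We have
$\omega_S\cong\sO_S$ and $\chi(\sO_S)=2$. On $S$ we have $H^2=16$, $H\cdot L=8$ and $L^2=-4$. A general
member $C$ of $|H|$ on $\bar{S}$ is an integral curve of arithmetic genus $9$, and it is singular at
the points of $C\cap\Sing\bar{S}$. Thus
\begin{equation}\label{equation:sing}
\text{the curves in $\Sing\bar{S}$ have total $H$-degree at most $9$, hence at most $8$.}
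\end{equation}

Let $\Delta\subset\bar{S}$ be a geometric curve without vertical components, possibly empty, and let
$j\geq 1$. We claim that
\begin{equation}\label{equation:h2}
H^2(\bar{S},I_\Delta(jL))=0\quad\text{if $H\cdot\Delta<8j$, or if $H\cdot\Delta=8j$ and
$\Delta\subset\Sing\bar{S}$.}
\end{equation}
Otherwise, Serre duality gives a nonzero map $I_\Delta(jL)\to\sO_{\bar{S}}$. It restricts to an
injection $I_{\Delta\cap C}(jL)\to\sO_C$, whose cokernel has length $H\cdot\Delta-8j$. So
$H\cdot\Delta\geq 8j$. If equality holds, then the ideal of the reduced scheme $\Delta\cap C$ is
invertible on $C$, and $C$ is smooth along $\Delta\cap C$. This proves \eqref{equation:h2}.

We have $h^0(S,L)=0$, $h^2(S,L)=0$ and $\chi(S,L)=2+L^2/2=0$. Hence $H^1(S,L)=0$. So if $\Delta$ is
irreducible and satisfies the condition in \eqref{equation:h2} for $j=1$, then $H^1(\Delta,L)=0$. In
that case
\begin{equation}\label{equation:minus-one}
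L\cdot\Delta\geq-\chi(\sO_\Delta)\geq-1.
\end{equation}

By \eqref{equation:test}, there is a geometric irreducible curve $\Delta\subset\bar{S}$ with
$L\cdot\Delta<-d/2$, where $d:=H\cdot\Delta$. It is not vertical. If $\Delta\subset\Sing\bar{S}$, then
$d\leq 8$ by \eqref{equation:sing}. Otherwise, set $L':=\frac{1}{2}H-L$. Then $H\cdot L'=0$,
$(L')^2=-8$ and $L'\cdot\Delta>d$. Lemma \ref{lemma:minus-two} and the Hodge index theorem give
\[
-2\leq\tilde{\Delta}^2<\frac{d^2}{16}-\frac{d^2}{8},
\]
so $d\leq 5$. In both cases \eqref{equation:minus-one} applies. We conclude that $L\cdot\Delta=-1$ and
$d=1$. In particular, $\Delta\cong\pr^1$.

\step{4}
Let $\Lambda\subset S$ be the union of the Galois conjugates of $\Delta$. Their number is divisible by
$8$, and we claim that it is $8$. If $\Delta\subset\Sing\bar{S}$, this follows from
\eqref{equation:sing}. Otherwise, let $a$ be the coefficient of $\Delta$ in $Z_S$. Pulling $Z_S$ back to
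$\tilde{S}$, we get
\[
-2a\leq a\tilde{\Delta}^2\leq D_Y\cdot\Delta=1-2m<-1.
\]
So $a>1/2$, and the claim follows from $H\cdot Z_S<8$.

Now $H\cdot\Lambda=8$, $L\cdot\Lambda=-8$ and $\chi(\sO_\Lambda)\leq 8$. By \eqref{equation:h2},
\[
h^0(S,I_\Lambda(2L))\geq\chi(S,2L)-\chi(\Lambda,2L)=-6-\bigl(-16+\chi(\sO_\Lambda)\bigr)\geq 2.
\]
Take a pencil in this system. Write the cycle of a general member, defined over $\Bbbk$, as $\Phi+F$,
where $\Phi\geq\Lambda$ is the fixed part and $F\neq 0$. We may assume that no component of $F$ is
vertical or lies in the base locus of $D_Y$, since $S$ contains only finitely many such curves. Then
$H\cdot F$ is a positive multiple of $8$. Since $H\cdot(\Phi+F)=16$, the cycle $\Phi-\Lambda$ is
vertical. Hence
\[
L\cdot F=2L^2-L\cdot\Phi\leq-8+8=0.
\]
By \eqref{equation:DY} we get $D_Y\cdot F<0$, which contradicts the choice of $F$. So $c\neq 2$, and the
proof is complete.
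\end{proof}

\subsection{The involutions}

Let $\Gamma\in\sG$. Since $L$ is nef and $L^3=2$, we have $h^0(Y,L)=4$, and $|L|$ defines a generically
finite morphism $\psi\colon Y\to\pr^3$ of degree $2$. Let $\iota_\Gamma\in\Bir(X)$ be the covering
involution. (For the numerical classification of such links with smooth centers, see \cite{CM}.)
Since $\psi$ contracts no divisor, $\iota_\Gamma$ acts on $Y$ as an isomorphism in codimension one. For
any divisor $A$ on $Y$ we have
\[
A+(\iota_\Gamma)_*A=\psi^*\psi_*A\sim(L^2\cdot A)L.
\]
Here $L^2\cdot H=8$ and $L^2\cdot E=6$. Suppose that $\sM\subset|nH|$ has multiplicity $\nu$ along
$\Gamma$. Then $(\iota_\Gamma)_*\sM\subset|n'H|$ has multiplicity $\nu'$ along $\Gamma$, where
\begin{equation}\label{equation:untwist}
n'=7n-6\nu,\qquad\nu'=8n-7\nu.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:main} \eqref{thm:main2}]
Let $\phi\colon X\dashrightarrow X'$ be a birational map to a Mori fiber space, and let
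$\sM\subset|nH|$ be as in Theorem \ref{thm:standard} \eqref{thm:standard1}. Suppose that $\phi$ is not
an isomorphism. By Propositions \ref{proposition:points} and \ref{proposition:curves}, there is
$\Gamma\in\sG$ with $\mult_\Gamma\sM>n$. By \eqref{equation:untwist}, replacing $\phi$ with
$\phi\circ\iota_\Gamma$ lowers $n$. After finitely many steps we reach an isomorphism. Hence $X$ is
birationally rigid, and $\Bir(X)$ is generated by $\Aut(X)$ and the $\iota_\Gamma$.

For $\alpha\in\Aut(X)$ we have $\alpha\iota_\Gamma\alpha^{-1}=\iota_{\alpha(\Gamma)}$. Consider a word
$\iota_{\Gamma_s}\circ\cdots\circ\iota_{\Gamma_1}$ with $s\geq 1$ and $\Gamma_j\neq\Gamma_{j+1}$, and
apply its letters successively to $|H|$. By \eqref{equation:untwist}, $\nu<n$ implies $n'>n$ and
$\nu'>n'$. The multiplicity $\nu''$ of the new system along any other curve of degree $8$ then satisfies
$\nu''<n'$, because $8(\nu')^2+8(\nu'')^2\leq 16(n')^2$. So $n$ increases at every step, and the word is
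not an automorphism. This gives the stated structure of $\Bir(X)$.

It remains to show that $\sG$ is infinite. Let $\sU\subset V\otimes\sO_X$ be as in Lemma
\ref{lemma:mukai}, and take a general $2$-dimensional subspace $W\subset V^\vee$. The degeneracy locus
of $W\otimes\sO_X\to\sU^\vee$ is a smooth curve $\Gamma$ of degree $c_2(\sU)\cdot H=8$, and the cokernel
is $I_\Gamma(H)$. Thus $Y$ is cut out in the projective bundle of lines in $\sU$ by two hyperplanes of
$\pr(V)$, and $L$ is the hyperplane class. So $|L|$ is base point free and
$L^3=c_3(V\otimes\sO_X/\sU)=2$. Let $\iota$ be the covering involution.

The map to $\pr^3$ sends $x\notin\bar{\Gamma}$ to the hyperplane $W+\sU_x^\perp$ of $V^\vee$. For general
$W$, it separates any two given points. The group $\Aut(\bar{X})$ is finite \cite[Theorem 1.1.2]{KPS}.
So $\iota$ is not biregular for general $W$.

On the other hand, $\iota$ acts on $Y$ as an isomorphism in codimension one, since $Y$ is a crepant
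resolution of its anti-canonical model. Suppose that $\psi$ contracts a divisor. Then $\iota$ fixes the
classes of $L$ and of the total exceptional divisor. These span $\Pic(Y)\otimes\Q$, so $\iota$ fixes $H$
and is biregular on $X$, a contradiction. Hence $\Gamma\in\sG$. As $W$ varies, these curves sweep out a
dense subset of $X$, so $\sG$ is infinite.
\end{proof}

\part{Examples and the other families}

\section{Construction of examples}\label{section:examples}

We use the following linear sections.
\begin{itemize}
\item
If $g=7$, let $\mathbf{q}$ be a nondegenerate quadratic form of rank $10$ with trivial discriminant and
trivial Clifford invariant. The two components $\M,\M'$ of the variety of its maximal isotropic subspaces
are defined over $\Bbbk$, and lie in mutually dual spaces $\pr^{15}$. Let $N\subset H^0(\M,\sO(1))$ be a
subspace of dimension $7$.
\item
If $g=9$, let $\M=\LGr(3,6)\subset\pr^{13}$. Its projective dual $\M'$ is the hypersurface defined by the
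quartic invariant of $\operatorname{Sp}_6$ (see \cite{IR}). Let $N\subset H^0(\M,\sO(1))$ be a subspace of
dimension $3$.
\end{itemize}
Let $X_N\subset\M$ be the zero locus of $N$, and set $C_N:=\M'\cap\pr(N)$. For general $N$, the variety $X_N$
is a prime Fano threefold of genus $g$, and $C_N$ is a smooth canonical curve of genus $7$ or $3$,
respectively. Let $\mathbb{G}$ be the Grassmannian which parametrizes the subspaces $N$.

\subsection{Generic linear sections}

\begin{proof}[Proof of Theorem \ref{thm:examples} \eqref{thm:examples1}]
Let $\Bbbk_0$ be the given field. If $g=9$, set $\Bbbk:=\Bbbk_0$. If $g=7$, set
$\Bbbk:=\Bbbk_0(t_1,t_2,t_3)$, and let $\mathbf{q}$ be the sum of the anisotropic Pfister form
$\langle\!\langle t_1,t_2,t_3\rangle\!\rangle$ and a hyperbolic plane. Let $X$ be the generic fiber of the
universal linear section over $\mathbb{G}$.

The universal linear section is a Grassmann bundle over $\M$, and its tautological bundle is pulled back
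from $\mathbb{G}$. Hence the restriction $\operatorname{CH}^*(\M)\to\operatorname{CH}^*(X)$ is surjective.

If $g=9$, the Schubert class of codimension $2$ has degree $8$, and those of codimension $3$ have degrees
$2$ and $4$. So every curve in $X$ has degree divisible by $8$, and every closed point has even degree. If
$g=7$, the only Schubert class of codimension $2$ is the square of the hyperplane class, of degree $12$.
Moreover, $\mathbf{q}$ has Witt index $1$ over $\Bbbk(\mathbb{G})$, so $X$ has no rational point.
\end{proof}

\subsection{The index of the dual curve}

Let $X$ be a prime Fano threefold of genus $9$ or $12$, and let $F$ be its Hilbert scheme of conics. By
\cite[Theorem 1.1.1]{KPS}, $\bar{F}$ is a $\pr^1$-bundle over a smooth curve of genus $3$ if $g=9$, and
$\bar{F}\cong\pr^2$ if $g=12$. The universal conic is a correspondence, which sends a $1$-cycle $R$ on $X$ to
a divisor class $D_R$ on $F$. For a curve $\gamma\subset\bar{F}$, the number $D_R\cdot\gamma$ is the
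intersection number of $R$ with the $2$-cycle swept out by the conics of $\gamma$. So
$D_R\equiv(\deg R)D_\ell$, where $\ell\subset\bar{X}$ is a line.

\begin{lemma}\label{lemma:incidence}
We have $D_\ell=e\gamma$, where $e\in\Z$ and $\gamma\subset\bar{F}$ is an irreducible curve. If $g=9$, then
$\gamma$ has geometric genus $3$ and $e\gamma^2=3$. If $g=12$, then $e\gamma^2=1$.
\end{lemma}

\begin{proof}
We use Iskovskikh's link centered at $\ell$ (see \cite[\S 4.3]{IP} or \cite[\S 4]{Fuj}). Let $E$ be the
exceptional divisor of the blowup of $\ell$. No smooth conic is flopped, and after the flop $H-2E$ is nef and
defines the blowup of a smooth curve. If $g=9$, this curve has genus $3$ and the contracted surface comes from
a member of $|3H|$. If $g=12$, the contracted surface comes from a member of $|H|$.

The general contracted curve is the strict transform of a conic meeting $\ell$. Conversely, a smooth conic
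meeting $\ell$ has non-positive intersection with $H-2E$. This remains true after the flop by the negativity
lemma, so the conic is contracted. Only finitely many singular conics meet $\ell$, since every line meets
finitely many lines and supports at most one non-reduced conic. Thus the conics meeting $\ell$ form, up to a
finite set, an irreducible curve $\gamma$ birational to the blown-up curve. Hence $D_\ell=e\gamma$, and
$e\gamma^2=D_\ell\cdot\gamma$ is $3$ or $1$, respectively.
\end{proof}

Recall that the \emph{index} of a variety is the greatest common divisor of the degrees of its closed points.

\begin{proposition}\label{proposition:index}
Assume that $X:=X_N$ and $C:=C_N$ are smooth of the expected dimensions.
\begin{enumerate}
\item\label{proposition:index1}
If $g=7$ and $C$ has index $12$, then every curve in $X$ has degree divisible by $12$.
\item\label{proposition:index2}
If $g=9$ and $C$ has index $4$, then every curve in $X$ has degree divisible by $8$.
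\end{enumerate}
\end{proposition}

\begin{proof}
Let $R\subset X$ be a curve of degree $d$.

\eqref{proposition:index1}
Let $\sU,\sU'$ be the tautological bundles of $\M,\M'$. On $X\times C$, the form $\mathbf{q}$ gives a map
$\sU'\to\sU^\vee$. By \cite[\S 3, Lemma 3.3]{Ku1}, its cokernel $\sE$ is a vector bundle of rank $2$, and the
K\"unneth component of $c_2(\sE)$ in $H^2(\bar{X})\otimes H^2(\bar{C})$ is $\frac{7}{12}H\cdot K_C$. Restrict
$c_2(\sE)$ to $R\times C$ and push it forward to $C$. We get a zero-cycle of degree $7d$, so $12$ divides $d$.

\eqref{proposition:index2}
The ruling of $\bar{F}$ is unique, so it descends to a smooth morphism $F\to C'$ onto a curve of genus $3$. We
first construct a morphism $C'\to C$ over $\Bbbk$.

On a smooth geometric conic, the bundle $\sU$ splits as $\sO\oplus\sO(-1)^{\oplus 2}$, because the Lagrangian
subspaces containing a fixed plane form only a line. So the conic lies in a unique quadric threefold of the form
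$Q_v:=\{U\in\bar{\M}\mid v\in U\}$. The sections in $N$ vanish on the plane of the conic, so the restriction of
$N$ to $Q_v\subset\pr^4$ has rank at most $2$. The rank is exactly $2$, since $\bar{X}$ contains no surface of
degree at most $2$. Thus a unique point of $\pr(N)$ gives a hyperplane section of $\bar{\M}$ containing $Q_v$.
This hyperplane section is singular: on a smooth one, every cycle of codimension $2$ has degree divisible by $8$
by the Lefschetz theorem. We obtain a rational map $F\dashrightarrow C$ over $\Bbbk$, and it factors through
$C'$. Hence the index of $C'$ is divisible by $4$.

By the Hurwitz formula, the curve $\gamma$ of Lemma \ref{lemma:incidence} is a section of the ruling. So
$K_{F/C'}\equiv-2\gamma+(\gamma^2)f$, where $f$ is a geometric fiber. Therefore
\[
2D_R+edK_{F/C'}\equiv 3df.
\]
The generic fiber of $F\to C'$ is a conic, and all fibers are smooth. So a divisor on $F$ of fiber degree zero
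is linearly equivalent to a pullback from $C'$. It follows that $4$ divides $3d$, and $d$ is even. The same
argument now applies to $D_R+\frac{ed}{2}K_{F/C'}$, and shows that $4$ divides $3d/2$.
\end{proof}

\subsection{Examples over the rational numbers}

\begin{proof}[Proof of Theorem \ref{thm:examples} \eqref{thm:examples2}]
If $g=7$, take $\mathbf{q}=x_1^2+\cdots+x_9^2-x_{10}^2$. It is the sum of a $3$-fold Pfister form and a
hyperbolic plane, so its discriminant and Clifford invariant are trivial. Fix an odd prime $p$. We will find
nonempty open subsets $O_\infty\subset\mathbb{G}(\R)$ and $O_p\subset\mathbb{G}(\Q_p)$ with the following
properties:
\begin{itemize}
\item
$X_N(\R)=\emptyset$ for $N\in O_\infty$;
\item
for general $N\in O_p$, the curve $C_N$ has index $12$ if $g=7$, and index $4$ if $g=9$.
\end{itemize}
By weak approximation, the points of $\mathbb{G}(\Q)$ lying in both sets are Zariski dense. The theorem then
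follows from Proposition \ref{proposition:index}. We proceed in four steps.

\step{1}
If $g=7$, then $\M(\R)=\emptyset$, and we take $O_\infty=\mathbb{G}(\R)$. If $g=9$, identify the real symplectic
space with $\C^3$. The form $dz_1\wedge dz_2\wedge dz_3$ is nonzero on every real Lagrangian subspace. So
$X_N(\R)=\emptyset$ if $N$ contains its real and imaginary parts. Since $\M(\R)$ is compact, this remains true for
all nearby $N$.

\step{2}
Let $C$ be a smooth curve of genus $h\geq 2$ whose index is a proper divisor $i$ of $2h-2$. By Riemann--Roch, it
has an effective divisor of degree $2h-2+i$. So it has a closed point whose degree is at most $3h-3$ and is not
divisible by $2h-2$.

The field $\Q_p$ has only finitely many extensions of degree at most $3h-3$. In a proper family, the absence of
points over a fixed finite extension is an open condition, by compactness. Now suppose that all closed points of
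one fiber of a proper family of curves over $\Q_p$ have degree divisible by $2h-2$. It follows that every nearby
smooth fiber of genus $h$ has index $2h-2$. So it suffices to find a single $N\in\mathbb{G}(\Q_p)$ such that all
closed points of $C_N$ have degree divisible by $12$ or $4$, respectively.

\step{3}
Let $g=7$. By \cite{Cl}, over a $p$-adic field there is a curve of genus $h$ with any prescribed index dividing
$2h-2$. Take a curve $C$ over $\Q_p$ of genus $7$ and index $12$. The Hilbert scheme of smooth tricanonical curves
is smooth, so its $p$-adic open subsets are Zariski dense. By Step 2, we may therefore assume that $\bar{C}$ has
no $g^1_4$.

By Mukai's theorem \cite{Mu}, the $10$-dimensional space of quadrics containing the canonical model of $C$ carries
a nondegenerate quadratic form, canonical up to a scalar. Sending a point to the space of quadrics singular there
embeds $C$ as a transverse linear section of one component of the variety of maximal isotropic subspaces. This
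construction is defined over $\Q_p$. The discriminant of the form is trivial, since $C$ lies in one component. The
Clifford invariant is $2$-torsion, and it is also killed by $7$, since $C$ spans a $7$-dimensional subspace of the
half-spin representation. So it is trivial.

Since $I^3(\Q_p)=0$, both this form and $\mathbf{q}$ are hyperbolic over $\Q_p$. Thus $C\cong C_N$ for some
$N\in\mathbb{G}(\Q_p)$.

\step{4}
Let $g=9$. Decompose the symplectic space as $V_2\oplus V_4$. Then $H^0(\M,\sO(1))$ contains $\Hom(V_2,V_5)$, where
$V_5$ is the primitive part of $\wedge^2V_4$ with its split quadratic form $\beta$. On this subspace, the quartic
invariant is a nonzero multiple of the discriminant of the binary form $\beta\circ\varphi$, for
$\varphi\in\Hom(V_2,V_5)$. Indeed, this discriminant spans the quartic invariants of
$\operatorname{SL}_2\times\operatorname{SO}_5$. Moreover, the subspace contains the vector
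$e_1\wedge e_2\wedge e_3+f_1\wedge f_2\wedge f_3$ (in a symplectic basis), at which the quartic invariant does not
vanish.

Let $K/\Q_p$ be the unramified quadratic extension, with conjugation $z\mapsto\bar{z}$. Choose a unit $\alpha\in K$
such that $-\alpha$ is not a square. On $K\oplus\Q_p\oplus K$, consider the form
\[
\beta(u,s,w):=\Tr(\alpha u^2)+s^2+p\Tr(w^2)-2w\bar{w}.
\]
It is unimodular of rank $5$, so it has Witt index $2$. We identify it with $V_5$ up to similarity, and we identify
$V_2$ with $K$. Let $N$ consist of the maps
\[
\varphi_{t,z}(\lambda):=\bigl(t\lambda,\ \Tr(z\lambda),\ \bar{z}\lambda\bigr),\qquad(t,z)\in\Q_p\oplus K.
\]
Since $\Tr(z\lambda)^2=\Tr(z^2\lambda^2)+2z\bar{z}\lambda\bar{\lambda}$, we get
\[
\beta(\varphi_{t,z}(\lambda))=\Tr(\theta\lambda^2),\qquad\theta:=\alpha t^2+z^2+p\bar{z}^2.
\]
Hence $C_N$ is the plane quartic $\theta\bar{\theta}=0$.

Suppose that $C_N$ has a point over a finite extension $K'/\Q_p$. Assume first that $K\not\subset K'$. Then $K'$ has
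odd residue degree, and $K\otimes K'$ is a field in which $\theta$ vanishes at the point. Choose primitive integral
coordinates $(t,z)$. In the residue field of $K\otimes K'$ we get $\alpha t^2+z^2=0$, and $-\alpha$ is not a square
there. So $t$ and $z$ both reduce to zero, a contradiction.

Thus $K\subset K'$. Over $K$, the curve $C_N$ is the union of the conic of the anisotropic form
$\langle\alpha,1,p\rangle$ and its conjugate. By Springer's theorem, $[K':K]$ is even. So $4$ divides $[K':\Q_p]$, as
required.
\end{proof}

\section{The other six families}\label{section:others}

\begin{proof}[Proof of Theorem \ref{thm:classification}]
Rigid threefolds are solid. By Theorems \ref{thm:main} and \ref{thm:examples}, the families $X_{12}$ and $X_{16}$ have
rigid forms. Let $X$ be a form of one of the other six families. It suffices to find a dominant rational map from $X$
to a curve whose general fibers are uniruled. Indeed, a relative minimal model program then ends with a Mori fiber
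space over a base of positive dimension. We treat the families in three steps.

\step{1}
Let $X$ be a form of $\pr^3$, $Q^3$, $V_4$ or $V_5$. Let $A$ be $\sO(2)$ in the first case, and the ample generator of
$\Pic\bar{X}$ otherwise. The system $|A|$ descends to a Severi--Brauer variety. Its period divides $2$, $3$, $2$, $2$,
respectively, because $K_X$ is defined over $\Bbbk$. Its index divides $h^0(A)=10$, $5$, $6$, $7$, respectively. Period
and index have the same prime factors, so the index is at most $2$. Hence twisted lines defined over $\Bbbk$ are Zariski
dense among the lines of $|A|$. A general one is a pencil of del Pezzo surfaces, parametrized by a conic.

\step{2}
Let $g=12$. By Lemma \ref{lemma:incidence}, the cycle $H^2$ gives a divisor of degree $22$ on the Severi--Brauer surface
$F$. Since $22$ is prime to $3$, we have $F\cong\pr^2$. So $X$ contains a smooth conic. Takeuchi's link centered at any
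smooth conic ends with a smooth quadric threefold (\cite{Tak}, \cite[Theorem 2.2]{KP18}). The link is canonical, so it is
defined over $\Bbbk$, and Step 1 applies.

\step{3}
Let $g=10$, and follow the notation of Lemma \ref{lemma:mukai}. The lines in $\M$ are parametrized by a smooth quadric
fivefold $Q\subset\pr(V)$, where $y\in Q$ corresponds to $\ell_y:=\{U\in\M\mid y\subset U\}$. Let $h$ be the hyperplane
class of $Q$. The spaces $H^0(\ell_y,\sO(1))$ form a twisted Cayley bundle of rank $2$ on $Q$, with $c_1=3h$ and
$c_2=3h^2$ (see \cite{Ot}).

The threefold $X$ is the base locus of a pencil $\{\M_t\}_{t\in\pr^1}$ of hyperplane sections of $\M$. The scheme
$F_t:=\{y\mid\ell_y\subset\M_t\}$ is the zero locus of a section of the above bundle. So it is nonempty, and each
component has dimension at least $3$. The set $\Sigma:=\{y\mid\ell_y\subset X\}$ has dimension $1$.

Let $P:=\{(x,y)\mid x\in X\cap\ell_y\}$, which is the $\pr^1$-bundle of lines in $\sU|_X$. If $(x,y)\in P$ and
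$y\notin\Sigma$, then $\ell_y$ lies in exactly one $\M_t$. Conversely, for $y\in F_t\setminus\Sigma$, the line $\ell_y$ meets
$X$ in exactly one reduced point. So we get a morphism from $P\setminus\{y\in\Sigma\}$ onto $\pr^1$, with fibers
$F_t\setminus\Sigma$.

The preimage in $P$ of a general hyperplane $\Pi\subset\pr(V)$ is birational to $X$. For general $t$, the surface
$F_t\cap\Pi$ is a local complete intersection, and it is smooth outside the finite set $\Sigma\cap\Pi$. So it is normal. By
adjunction its canonical class is $(-5+3+1)h=-h$, so it is uniruled. This gives the required map. (The fibers have degree
$6$; compare the sextic del Pezzo fibrations in \cite{Fuk}.)
\end{proof}

\end{document}
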